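\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,amscd}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}
\def\af{\mathfrak{a}}\def\gf{\mathfrak{g}}\def\hf{\mathfrak{h}}
\def\kf{\mathfrak{k}}\def\lf{\mathfrak{l}}\def\nf{\mathfrak{n}}
\def\pf{\mathfrak{p}}\def\sf{\mathfrak{s}}\def\tf{\mathfrak{t}}
\def\uf{\mathfrak{u}}
\def\Ac{\mathcal{A}}\def\Bc{\mathcal{B}}\def\Cc{\mathcal{C}}
\def\Dc{\mathcal{D}}\def\Ec{\mathcal{E}}\def\Kc{\mathcal{K}}
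\def\Mc{\mathcal{M}}\def\Oc{\mathcal{O}}\def\Pc{\mathcal{P}}
\def\Sc{\mathcal{S}}\def\U{\mathcal{U}}\def\Zc{\mathcal{Z}}
\def\la{\langle}\def\ra{\rangle}\def\e{\varepsilon}

\title[A multiplicity formula]
{Automatic continuity and a multiplicity formula for real spherical spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{22E45, 22E46, 43A85}
\keywords{Real spherical space, Harish-Chandra module, automatic continuity,
comparison theorem}

\begin{document}

\begin{abstract}
Let $G/H$ be a real spherical space and $V$ a Harish-Chandra module. Assume
that $H$ is stable under the Cartan involution, or is parabolically induced
from such a subgroup. It is shown that every $\hf$-invariant linear form on $V$
is continuous. This replaces the multiplicity bound of Kr\"otz and
Schlichtkrull by an exact formula. For linear $G$ the corresponding comparison
theorem is proved in all homological degrees. Both statements can fail for
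other real spherical subgroups, but for linear $G$ the $\hf$-homology of the
smooth completion of $V$ is always finite dimensional and Hausdorff.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a real reductive group with Cartan involution $\theta$ and maximal
compact subgroup $K$. Let $Z=G/H$ be {\it real spherical}, which means that the
minimal parabolic subgroups $P=MAN$ of $G$ have open orbits on $Z$. The Lie
algebra $\hf$ of $H$ is assumed to be algebraic. For a Harish-Chandra module
$V$ and its smooth completion $V^\infty$, Kr\"otz and Schlichtkrull proved in
\cite{KS}, Thm.~3.2, that
\begin{equation}\label{old}
\dim\Hom_H(V^\infty,\C)\le \dim (V/\hf_{\lim}V)^{K_1}.
\end{equation}
Here $\hf_{\lim}$ is the horospherical degeneration of $\hf$ and $K_1$ is a
certain compact subgroup of $H$. Other upper bounds are due to Kobayashi and
Oshima \cite{KO} and to Aizenbud, Gourevitch and Minchenko \cite{AGM}. The
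inequality (\ref{old}) is often strict. For $H=K$ and a generic spherical
principal series the left side is $1$, and the right side is the order of the
Weyl group.

In this paper the multiplicity is determined exactly. We show that if $H$ is
$\theta$-stable, then every $\hf$-invariant linear form on $V$ extends
continuously to $V^\infty$, so that
\begin{equation}\label{new}
\dim\Hom_H(V^\infty,\C)=\dim (V/\hf V)^{K\cap H}.
\end{equation}
After a conjugation this applies to all reductive real spherical subgroups.
More generally, Thm.~\ref{main} gives (\ref{new}) when the unipotent radical of
$H$ is that of a parabolic subgroup of $G$.

Such {\it automatic continuity} is a theorem of Casselman for $H=N$ (see
\cite{BK}, Thm.~11.4), and of van den Ban, Brylinski and Delorme for symmetric
spaces (\cite{BaD}, \cite{BrD}). For other reductive spherical subgroups it is
recorded as an open problem in \cite{Li}; see also the introduction of
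\cite{KKS}. A special case is Kobayashi's expectation that symmetry breaking
operators between Harish-Chandra modules are continuous for pairs of finite
multiplicity (see \cite{FO}, where examples of rank one are treated). We
confirm it in Cor.~\ref{sbo}.

Automatic continuity is the case $p=0$ of a more general problem. According to
the comparison conjecture, as formulated by Aizenbud, Gourevitch, Kr\"otz and
Liu in \cite{AGKL}, the natural maps
\begin{equation}\label{comp}
H_p(\hf,V)\longrightarrow H_p(\hf,V^\infty)
\end{equation}
should be bijective for all $p$ and all real spherical $\hf$. For $\hf=\nf$
this is Casselman's comparison theorem (\cite{HT}, \cite{LLY}), which Xiao and
Yu \cite{XY} recently extended, in the appropriate form, to all parabolic
subgroups.

For linear $G$ we prove in Thm.~\ref{higher} that (\ref{comp}) is bijective for
all $p$, under the same hypothesis on $H$ as above. This answers a question of
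Li \cite{Li}. The hypothesis cannot be omitted. In Thm.~\ref{counter} we give a
self-normalizing spherical subalgebra of $\mathfrak{sl}(2,\R)^3$ for which
automatic continuity fails for {\it every} choice of $K$. Thus the conjecture
is false in its full generality, and we have no formula for the multiplicity
which covers all $H$.

One consequence of the conjecture does hold in general. For linear $G$ and
every real spherical $\hf$ we show that all the spaces $H_p(\hf,V^\infty)$ are
finite dimensional and Hausdorff. For $p=0$ this was obtained in \cite{AGKL}
under the assumption, added in the erratum, that $H_\C$ has finitely many
orbits on $G_\C/P_\C$. For $p>0$ it is listed as open in \cite{Li}, even for
reductive $H$.

The proofs take place on $G/K$. An invariant form on $V$ is a formal
$\hf$-invariant solution, at the origin, of a system of differential equations
whose characteristic covectors are nilpotent. We show that the level sets of a
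suitable $H$-invariant function are non-characteristic for invariant solutions,
uniformly from the $H$-orbit of the origin out to infinity. A single weighted
estimate, proved in the last section, then turns formal solutions into global
solutions of moderate growth. The use of complexes of differential operators on
$G/K$ for comparison problems goes back to Bunke and Olbrich \cite{BO}. The
estimate is a quantitative form of non-characteristic deformation (see
\cite{KaSch}), obtained by conjugating the complex with an exponential weight
in the manner of Carleman and of Witten \cite{Wi}.

\section{Nilpotent covectors on real spherical spaces}\label{geo}

Let $\mathbf G$ be a connected reductive algebraic group over $\R$, and let $G$
be a finite covering group of an open subgroup of $\mathbf G(\R)$. We call $G$
{\it linear} if the covering is trivial. Throughout, $H<G$ is a closed real
spherical subgroup with finitely many components, and $\hf$ is the Lie algebra
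of a connected algebraic subgroup $\mathbf H<\mathbf G$. In this section $H$ is
connected. As only the image of $G$ in $\mathbf G(\R)$ matters here, we may
take $G$ to be linear in the proofs.

Let $\gf=\kf+\sf$ be the Cartan decomposition and $P=MAN$ a minimal parabolic
subgroup with $\af\subset\sf$. Let $W$ be the Weyl group of $\af$. We fix an
invariant symmetric form $\kappa$ on $\gf$ for which
$\la X,Y\ra=-\kappa(X,\theta Y)$ is an inner product, and $\hf^\perp$ refers to
$\kappa$. Every real algebraic representation of $\mathbf G$ is given an inner
product for which $K$ acts orthogonally and $\sf$ symmetrically. Inner products
are extended to Hermitian forms on complexifications. An element of $\gf_\C$ is
{\it nilpotent} if all homogeneous invariant polynomials of positive degree
vanish on it. For elements of $\sf_\C$ one can equally well use the
$K$-invariant polynomials on $\sf$ (see \cite{KR}).

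We need the following known facts.

\begin{prop}\label{known}\
\begin{enumerate}
\item $P$ has finitely many orbits on $Z$.
\item $G=\Omega A\mathcal W H$ for a compact set $\Omega\subset G$ and a finite
set $\mathcal W\subset G$.
\item Every limit of conjugates of $\hf$ in the Grassmannian of $\gf$ is an
algebraic real spherical subalgebra.
\end{enumerate}
\end{prop}

For (1) see \cite{KS1}. Statement (2) is a weak form of the polar decomposition
(\cite{KKSS}, Thm.~5.13, and \cite{KKS}, Sect.~3.4). In the full form $A$ is
replaced by the compression cone. This shows that each limit in (3) is
conjugate to a boundary degeneration of a conjugate of $\hf$ (see also
\cite{KuS}), and these are algebraic and real spherical by \cite{KKS},
Sect.~3.3.

Our first lemma is a real substitute for a finiteness property of the moment
map of a complex spherical variety, which is due to Knop \cite{Kn}. No relation
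between $H$ and $K$ is assumed.

\begin{lemma}\label{inv}
Let $p$ be an $\hf$-invariant homogeneous polynomial on $\hf^\perp$ of positive
degree. Then $p(e)=0$ for every nilpotent $e\in(\sf\cap\hf^\perp)_\C$.
\end{lemma}

\begin{proof}
We may assume that $p$ is real. It defines a $G$-invariant function $\tilde p$
on $T^*Z=G\times_H\hf^\perp$. The Hamiltonian flow of $\tilde p$ therefore
preserves the moment map $\mu([g,\xi])=\Ad(g)\xi$.

Let $\lambda\in\af$. Since $\nf=\pf^\perp$, the set $\mu^{-1}(\lambda+\nf)$
consists of the covectors which take the value $\kappa(\lambda,T)$ on the
vector field of $T$, for all $T\in\pf$. Now $\kappa(\lambda,\cdot)$ is a
$P$-invariant character of $\pf$. Hence the part of $\mu^{-1}(\lambda+\nf)$
over a $P$-orbit is either empty, or it consists of all covectors whose
restriction to the orbit agrees with a fixed closed $1$-form. Thus
$\mu^{-1}(\lambda+\nf)$ is a finite union of Lagrangian submanifolds. The
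Hamiltonian field of $\tilde p$ is tangent to each of them, for otherwise its
flow would sweep out a manifold of dimension $\dim Z+1$ inside the union.
Consequently $\tilde p$ is locally constant on each of them. In particular, for
every $g\in G$ the polynomial $p$ is constant on the affine space
$\hf^\perp\cap\Ad(g^{-1})(\lambda+\nf)$.

It follows that there is a homogeneous polynomial $p_g$ on $\af$, of the same
degree as $p$, such that
$$\xi\in\hf^\perp,\ \Ad(g)\xi\in\lambda+\nf\quad\Longrightarrow\quad
p(\xi)=p_g(\lambda).$$
Let $g_1,\dots,g_l$ represent $P\backslash G/H$ and put
$$\Delta(t,\lambda)=\prod_{i=1}^l\prod_{w\in W}\big(t-p_{g_i}(w\lambda)\big).$$
By Chevalley's theorem the coefficients extend to $K$-invariant polynomials on
$\sf$. Given $\xi\in\sf\cap\hf^\perp$, choose $k\in K$ with
$\lambda=\Ad(k)\xi\in\af$ and write $k=bg_ih$ with $b\in P$, $h\in H$. Then
$\Ad(g_ih)\xi\in\lambda+\nf$, whence $p(\xi)=p_{g_i}(\lambda)$. Therefore
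$\Delta(p(\xi),\xi)=0$ on $\sf\cap\hf^\perp$, and then also on its
complexification. At $\xi=e$ this identity reads $p(e)^{l|W|}=0$.
\end{proof}

Let $\X=G/K$, with origin $o$, and put $\hf^g=\Ad(g^{-1})\hf$. The gradient of
a function $f$ at $go\in\X$ is regarded as an element $\nabla f(g)\in\sf$. It
lies in $(\hf^g)^\perp$ if $f$ is $H$-invariant. For a non-zero vector $v$ in a
real algebraic representation let $f_v(go)=\log|g^{-1}v|$. Then
\begin{equation}\label{grad}
\kappa(\nabla f_v(g),T)=-\frac{\la Tg^{-1}v,g^{-1}v\ra}{|g^{-1}v|^2}
\qquad(T\in\gf),
\end{equation}
and each covariant derivative $\nabla^jf_v$ with $j\ge1$ is bounded.

\begin{lemma}\label{infty}
Let $v\in E$ and $v'\in E'$ span $H$-stable lines in real algebraic
representations, let $k>0$, and assume that $f=kf_v-f_{v'}$ is $H$-invariant.
Let $g_\nu\in G$ be a sequence with
$$f(g_\nu o)\to\infty,\qquad \nabla f(g_\nu)\to X,\qquad
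\hf^{g_\nu}\to\hf_\infty.$$
Then $X+i\xi$ is not nilpotent for any $\xi\in\sf\cap\hf_\infty^\perp$. In
particular $X\ne0$.
\end{lemma}

\begin{proof}
After passing to a subsequence we have $g_\nu^{-1}\in\omega_\nu a_\nu wH$ with
$\omega_\nu\to\omega$, $a_\nu\in A$ and $w$ fixed. Consider the finite set of
linear forms $\gamma$ on $\af$ which consists of the differences of two weights
of $E$, of $E'$ or of $\bigwedge^{\dim\hf}\gf$, together with the forms
$k\mu-\mu'$ for weights $\mu$ of $E$ and $\mu'$ of $E'$. We may assume that
each $\gamma(\log a_\nu)$ converges in $[-\infty,\infty]$. There is $Y\in\af$
such that $\gamma(Y)$ is positive, zero or negative according as the limit is
$+\infty$, finite or $-\infty$. Indeed, take for large $\nu$ the orthogonal
projection of $\log a_\nu$ to the common kernel of the forms with finite limit;
it differs from $\log a_\nu$ by a bounded amount.

Among the weights which occur in $wv$ choose $\mu$ such that
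$a_\nu^{\mu_1-\mu}$ is bounded for all other occurring weights $\mu_1$. Then
$a_\nu^{-\mu}a_\nu wv$ converges to a non-zero eigenvector of $Y$ with
eigenvalue $\mu(Y)$. The same applies to $wv'$, with a weight $\mu'$, and to
the top exterior power of $\Ad(w)\hf$. Hence $Y'=\Ad(\omega)Y$ normalizes
$\hf_\infty$. Furthermore $f(g_\nu o)=(k\mu-\mu')(\log a_\nu)+O(1)$, so that
(\ref{grad}) gives
$$\kappa(X,Y')=-(k\mu-\mu')(Y)<0.$$
The linear form $\kappa(\cdot,Y')$ on $\hf_\infty^\perp$ is
$\hf_\infty$-invariant, and its value at $X+i\xi$ has non-zero real part. By
Prop.~\ref{known}(3) we can apply Lemma \ref{inv} to $\hf_\infty$, and the
assertion follows.
\end{proof}

We now formulate the geometric input for the analysis. Let $f$ be a smooth real
$H$-invariant function on $\X$ for which $\Cc=\{f\le0\}$ is non-empty and
compact modulo $H$. On $\X\setminus\Cc$ put
$$s=\log(e^f-1),\qquad\delta=\dist(\cdot,\Cc),\qquad\ell=\min\{1,\delta\}.$$
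We call $f$ a {\it barrier} with {\it core} $\Cc$ if the following two
conditions hold.

\begin{enumerate}
\item[(B1)] There are positive constants such that on $\X\setminus\Cc$
$$c\,\ell^2e^{c\delta}\le e^s\le C\ell e^{C\delta},\quad
|\nabla s|\ge c\,\ell^{-1},\quad |\nabla^js|\le C_j\ell^{-j}\ \ (j\ge1).$$
\item[(B2)] Every sequence $g_\nu\in G$ with $g_\nu o\notin\Cc$ has a
subsequence along which $\nabla f(g_\nu)/|\nabla f(g_\nu)|$ has a limit $X$,
and $X+i\xi$ is not nilpotent for any $\xi\in\sf$ orthogonal to $\tf$. Here
$\tf\subset\sf$ is the space of all limits of the $\sf$-components of sequences
$T_\nu\in\hf^{g_\nu}$ for which $\ell(g_\nu o)T_\nu$ is bounded.
\end{enumerate}

Note that if $\hf^{g_\nu}\to\hf_\infty$, then every $\xi\in\sf$ orthogonal to
$\tf$ belongs to $\hf_\infty^\perp$.

\begin{prop}\label{bar1}
There is a function $f$ such that $f-c$ is a barrier for every $c\ge0$.
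\end{prop}

\begin{proof}
By Chevalley's theorem $\mathbf H$ is the stabilizer of a line $\R v$ in some
representation $E$. For a suitable $k$ the boundary of the orbit
$\mathbf G(\C)[v]\subset\mathbb P(E_\C)$ is the zero set of the real forms of
degree $k$ which vanish on it. Let $E'$ be the dual of the space of these forms
and $\Psi:E\to E'$ the evaluation map. The function $|\Psi(w)|/|w|^k$ is
continuous on the closure of the orbit and vanishes precisely on the boundary.
Hence, with $v'=\Psi(v)$, the $H$-invariant function $f=kf_v-f_{v'}$ has
sublevel sets which are compact modulo $H$.

If $X+i\xi\in\sf_\C$ is nilpotent, then $|\xi|=|X|$. Thus Lemma \ref{infty} and
compactness give a number $c_0\ge f(o)$ with the following property. On
$\{f\ge c_0\}$ the length of $\nabla f$ has a positive lower bound, and
$\nabla f(g)+i\xi$ is not nilpotent for $\xi\in\sf\cap(\hf^g)^\perp$. We
replace $f$ by $f-c_0$.

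Let $c\ge0$. The gradient flow shows that $f-c$ is comparable with the distance
to $\{f\le c\}$ outside this set, and (B1) follows. In (B2) we may assume that
either $f(g_\nu o)\to\infty$ or $g_\nu$ converges modulo $H$. Both cases have
been dealt with.
\end{proof}

Assume now that $\hf$ is $\theta$-stable. Put $K_H=K\cap H$,
$\sf_H=\sf\cap\hf$ and $\sf_Z=\sf\cap\hf^\perp$. By Mostow's theorem \cite{Mo}
the map
\begin{equation}\label{mostow}
H\times_{K_H}\sf_Z\to\X,\qquad[h,Y]\mapsto h\exp(Y)o
\end{equation}
is a diffeomorphism, and $|Y|$ is the distance from $h\exp(Y)o$ to $Ho$. In
this case the core can be shrunk to a single orbit. The proof is in the spirit
of Kempf and Ness \cite{KN}.

\begin{prop}\label{bar2}
If $\hf$ is $\theta$-stable, there is a barrier with core $Ho$.
\end{prop}

\begin{proof}
Since $\mathbf H$ is reductive, it is the stabilizer of a vector $v_1$ in some
representation $E_1$. Let $E$ be the sum of $E_1$ and its twist by $\theta$,
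and let $v=(v_1,v_1)$, normalized to length $1$. The interchange of the two
summands is an isometry which fixes $v$ and implements $\theta$. Put $f=2f_v$.
Then
$$e^{f(\exp(Y)o)}=\la\cosh(2Y)v,v\ra\qquad(Y\in\sf_Z).$$
As $Yv\neq0$ for $Y\ne0$, this function increases along every ray, with
positive derivative and at least quadratic growth. Hence $\Cc=Ho$, the sublevel
sets of $f$ are compact modulo $H$, and $\nabla f\ne0$ outside $\Cc$.

Define a symmetric operator $S$ on $\hf^\perp$ by
$\la SY,Y'\ra=\la Yv,Y'v\ra$. It is positive definite and commutes with
$\theta$. It also commutes with $\ad\hf$, because $\hf$ annihilates $v$ and is
closed under adjoints. From (\ref{grad}) we obtain
\begin{equation}\label{hess}
\nabla f(\exp Y)=4SY+O(|Y|^2)\qquad(Y\in\sf_Z,\ Y\to0).
\end{equation}
Thus $f\asymp\delta^2$ and $|\nabla f|\asymp\delta$ for $\delta\le1$. Lemma
\ref{infty}, with $E'$ trivial, gives $|\nabla f|\asymp1$ and hence
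$f\asymp\delta$ for $\delta\ge1$. This proves (B1). For (B2) we may assume that
$\delta(g_\nu o)$ converges in $[0,\infty]$. If the limit is $\infty$, Lemma
\ref{infty} applies.

Suppose the limit is finite and positive. We may assume $g_\nu\to g$. Let
$\xi\in\sf\cap(\hf^g)^\perp$ and suppose that $e=\nabla f(g)+i\xi$ is
nilpotent. By Lemma \ref{inv} and the Hilbert--Mumford criterion, $e$ is
contracted to $0$ by a cocharacter of $g^{-1}\mathbf H(\C)g$. This cocharacter
fixes $w=g^{-1}v$. After conjugating it within the parabolic subgroup of
$\mathbf G(\C)$ which it defines, we may assume that its generator is
$\Lambda=\Lambda_1+i\Lambda_2\in\sf+i\kf$. This conjugation does not change the
weight filtrations. So $\Lambda$ is Hermitian, only positive eigenvalues of
$\ad\Lambda$ occur in $e$, and only non-negative eigenvalues of $\Lambda$ occur
in $w$. By (\ref{grad}),
$$0=\re\kappa(e,\Lambda)=\kappa(\nabla f(g),\Lambda_1)
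=-2\la\Lambda w,w\ra/|w|^2,$$
and therefore $\Lambda w=0$. Then only positive eigenvalues occur in $ew$, so
$$0=\re\la ew,w\ra=-\tfrac12|\nabla f(g)|^2|w|^2.$$
This is a contradiction.

Suppose finally that the limit is $0$. Using the actions of $H$ and $K$ we may
assume $g_\nu=\exp Y_\nu$, where $Y_\nu\to0$ in $\sf_Z$ and
$Y_\nu/|Y_\nu|\to Y$. By (\ref{hess}), $X$ is a positive multiple of $SY$. The
sequences $\Ad(g_\nu^{-1})T$ for $T\in\sf_H$ and
$|Y_\nu|^{-1}\Ad(g_\nu^{-1})T$ for $T\in\kf_H$ show that
$$\tf\supset\sf_H+[\kf_H,Y].$$
Suppose that $\xi$ is orthogonal to $\tf$ and $e=X+i\xi$ is nilpotent. Then
$e\in(\sf_Z)_\C$. As before, but now conjugating within $\mathbf H(\C)$, we
find $\Lambda=\Lambda_1+i\Lambda_2\in\sf_H+i\kf_H$ such that only positive
eigenvalues of $\ad\Lambda$ occur in $e$. Hence
$\la S^{-1}[\Lambda,e],e\ra>0$. On the other hand,
$S^{-1}[\Lambda_1,e]\in\kf_\C$ is orthogonal to $e$, and $S^{-1}\ad\Lambda_2$
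is real and skew-symmetric. Thus
$$\la S^{-1}[\Lambda,e],e\ra=2\la[\Lambda_2,S^{-1}X],\xi\ra=0,$$
since $[\Lambda_2,Y]\in\tf$. This contradiction completes the proof.
\end{proof}

\section{The multiplicity formula}\label{mult}

For a finite dimensional $K$-module $F$ let
$I(F)=\U(\gf)\otimes_{\U(\kf)}F$. The smooth sections of the bundle
$G\times_KF^*$ over $\X$ form the space
$$\Ec(F)=\Hom_{\gf,K}(I(F),C^\infty(G)),$$
where $C^\infty(G)$ carries the right regular action. Endomorphisms of $I(F)$
act on it as $G$-invariant differential operators. The algebraic dual $I(F)^*$
is the space of formal sections at $o$, and evaluation at the identity of $G$
is the Taylor map $\Ec(F)\to I(F)^*$. It intertwines the left regular action of
$\gf$ with the dual action.

Let $\Ac_k$ be the space of smooth functions on $G$ all of whose right
derivatives are $O(e^{k\dist(o,go)})$. Under right translation this is a smooth
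Fr\'echet representation of moderate growth. We put
$$\Ac(F)=\bigcup_k\Hom_{\gf,K}(I(F),\Ac_k)\subset\Ec(F).$$
By the Casselman--Wallach theorem (\cite{W2}, Ch.~11, or \cite{BK}) the functor
$V\mapsto V^\infty$ is exact, and every $(\gf,K)$-map from $V$ into a smooth
Fr\'echet representation of moderate growth extends continuously to $V^\infty$.
Thus matrix coefficients identify the continuous dual of $V^\infty$ as
\begin{equation}\label{cw}
V^{-\infty}=\bigcup_k\Hom_{\gf,K}(V,\Ac_k).
\end{equation}

By a {\it system} on $F$ we mean a tuple $D_1,\dots,D_r$ of commuting
endomorphisms of $I(F)$ of order at most $m$, where $m>\dim\X$, with the
following property. Their symbols of order $m$ are scalar, given by real
polynomials $p_1,\dots,p_r$ on $\sf$, and all common zeros of the $p_j$ in
$\sf_\C$ are nilpotent. If the $D_j$ act on a space $\Mc$, we denote by
$\Kc(\Mc)$ the Koszul complex $\bigwedge^\bullet\C^r\otimes\Mc$ with
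differential $d=\sum_j(\mathbf e_j\wedge)\otimes D_j$.

The analytic part of the argument is contained in the next statement. Its proof
is postponed to Section \ref{est}. A section is called {\it flat} on $\Cc$ if
all its derivatives vanish there.

\begin{prop}\label{vanish}
Let $H$ be connected, and let $\Cc$ be the core of a barrier. Let
$\Ac(F)^\hf_\Cc$ be the space of $\hf$-invariant sections in $\Ac(F)$ which are
flat on $\Cc$. Then for every system on $F$ the complex $\Kc(\Ac(F)^\hf_\Cc)$
is exact.
\end{prop}

Our hypothesis on $H$ is the following.

\begin{enumerate}
\item[(R)] There is a parabolic subgroup $Q=LU$, with $L=Q\cap\theta(Q)$, such
that $\hf=(\lf\cap\hf)+\uf$ and $\lf\cap\hf$ is $\theta$-stable. Moreover, $K$
meets every component of $H$.
\end{enumerate}

With $Q=G$ this says that $H$ is $\theta$-stable, and with $Q=P$ it includes
$H=N$. If the unipotent radical of $\mathbf H$ is that of a parabolic subgroup,
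then (R) holds for a suitable choice of $\theta$.

\begin{prop}\label{taylor}
Assume {\rm(R)}. For every system on $F$ the Taylor map
$$\Kc(\Ac(F)^\hf)\longrightarrow\Kc\big((I(F)^*)^\hf\big)$$
is a quasi-isomorphism.
\end{prop}

\begin{proof}
We may assume that $H$ is connected. Let first $Q=G$. The kernel of the Taylor
map on $\Ac(F)^\hf$ is $\Ac(F)^\hf_{Ho}$. By Props.~\ref{bar2} and \ref{vanish}
it remains to prove surjectivity. We use
$(T,Y)\mapsto\exp(T)\exp(Y)$, for $(T,Y)\in\sf_H\times\sf_Z$, as coordinates on
$\X$ and to trivialize the bundle. An $\hf$-invariant formal section is
annihilated by the Euler field in $T$. Hence it is a $K_H$-equivariant power
series in $Y$ alone. By Borel's lemma and averaging over $K_H$, it is the
Taylor series of a compactly supported equivariant function on $\sf_Z$. By
(\ref{mostow}) this function extends to an $H$-invariant section with bounded
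derivatives.

The general case reduces to this one for $L$. The subalgebra $\lf\cap\hf$ is
algebraic. It is real spherical in $\lf$, because the minimal flag manifold of
$L$ is a $Q$-orbit in $G/P$ on which $U$ acts trivially and $H$ has finitely
many orbits. By the Poincar\'e--Birkhoff--Witt theorem
$$I(F)/\uf I(F)=\U(\lf)\otimes_{\U(\kf\cap\lf)}F.$$
The $D_j$ induce endomorphisms of this module with symbols
$p_j|_{\sf\cap\lf}$, that is, a system for $L$. Since $G=ULK$, restriction to
$L$ identifies the $U$-invariant sections over $\X$ with the sections over
$L/(K\cap L)$, compatibly with the $D_j$ and the Taylor maps. The growth
conditions correspond, as $\dist(o,lo)\le\dist(o,ulo)$ for $u\in U$, $l\in L$.
Thus the map in the proposition is the same for $(G,\hf)$ and for
$(L,\lf\cap\hf)$.
\end{proof}

\begin{theorem}\label{main}
Let $G/H$ be real spherical and assume {\rm(R)}. Let $V$ be a Harish-Chandra
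module. Then every $\hf$-invariant linear form on $V$ extends continuously to
$V^\infty$. In particular
$$\dim\Hom_H(V^\infty,\C)=\dim(V/\hf V)^{K\cap H}.$$
\end{theorem}

\begin{proof}
Choose a surjection $I(F)\to V$. Let $q_1,\dots,q_r$ be real homogeneous
generators of the invariant polynomials on $\gf$, and let $z_1,\dots,z_r$ be
their symmetrizations in the center of $\U(\gf)$. For a sufficiently divisible
$m$ there is a monic polynomial $D_j$ in $z_j$, of degree $m/\deg q_j$, which
annihilates $V$. The $D_j$ form a system on $F$, with symbols $q_j|_\sf$.

An $\hf$-invariant form $\eta$ on $V$ is a $0$-cocycle in $\Kc((I(F)^*)^\hf)$.
By Prop.~\ref{taylor} it is the Taylor series of a section $u:I(F)\to\Ac_k$
with $D_ju=0$ for all $j$. These equations are elliptic, so $u$ is analytic. If
$x$ is in the kernel of $I(F)\to V$, then $u(x)$ vanishes to infinite order on
$K$, and hence $u(x)=0$. Thus $u$ factors through $V$, and $\eta$ is continuous
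by (\ref{cw}). Its extension is invariant under the identity component of $H$.
By (R), it is $H$-invariant if and only if $\eta$ is $K\cap H$-invariant.
\end{proof}

\begin{cor}\label{sbo}
Let $G'<G$ be a $\theta$-stable open subgroup of the preimage of
$\mathbf G'(\R)$, for a connected reductive subgroup $\mathbf G'<\mathbf G$.
Assume that $(G\times G')/\operatorname{diag}G'$ is real spherical. Then
$$\Hom_{G'}(V^\infty,V_1^\infty)=\Hom_{\gf',K\cap G'}(V,V_1)$$
for all Harish-Chandra modules $V$ of $G$ and $V_1$ of $G'$.
\end{cor}

\begin{proof}
A map on the right side is an invariant form on $V\otimes\tilde V_1$, where
$\tilde V_1$ is the contragredient module. By Thm.~\ref{main} it extends to a
continuous invariant bilinear form on $V^\infty\times\tilde V_1^\infty$. This
form is continuous in the second variable for one of the Hilbert Sobolev norms
on $\tilde V_1^\infty$. It thus gives a continuous $G'$-map from $V^\infty$ to
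the dual Hilbert completion of $V_1$. Its image consists of smooth vectors, and
so lies in $V_1^\infty$.
\end{proof}

For example, the multiplicity one theorems of Sun and Zhu \cite{SZ} for the
Gross--Prasad pairs are valid for Harish-Chandra modules.

\section{A counterexample}

Some condition on the position of $K$ is clearly needed in Thm.~\ref{main}. Let
$H\ne K$ be a maximal compact subgroup of $\mathrm{PSL}(2,\R)$ and $V$ an
irreducible principal series. Then the $\hf$-invariant forms on $V$ are the
solutions of a three-term recursion, so $\dim V/\hf V=2$, while the
multiplicity is $1$. We now show that for general $H$ no position of $K$ will
do.

Let $G=\mathrm{PSL}(2,\R)^3$ act on the product of three upper half planes, and
let $H$ consist of the maps
$$(\zeta_j)_j\mapsto(a\zeta_j+b_j)_j,\qquad a>0,\quad b_1+b_2+b_3=0.$$
The half spaces $\pm(x_1+x_2+x_3)>0$ in $\R^3$ are open $H$-orbits in
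$G/P=\mathbb P^1(\R)^3$. As $G$ is split, $H$ is even absolutely spherical. One
checks at once that $\hf$ is its own normalizer.

\begin{theorem}\label{counter}
For every maximal compact subgroup $K<G$ there is an irreducible
$(\gf,K)$-module $V$ in the discrete series with
$$\dim V/\hf V=1,\qquad\Hom_H(V^\infty,\C)=\{0\}.$$
\end{theorem}

\begin{proof}
Let $\pi_+$ and $\pi_-$ be the discrete series representations on holomorphic
and antiholomorphic $1$-forms. We use the Kirillov model, which is obtained by
Fourier transformation of the boundary values. The smooth vectors of $\pi_\pm$
are the functions $t\psi(t)$ on the half line $\pm t\ge0$, with $\psi$ a
Schwartz function on $\R$. The map $\zeta\mapsto a\zeta+b$ acts by
$\varphi(t)\mapsto e^{-ibt}\varphi(at)$. The vectors which are finite under the
stabilizer of $x+iy$ form the space $te^{-(\pm y+ix)t}\C[t]$.

Let $K$ be the stabilizer of $(x_j+iy_j)_j$. For a triple of signs $\epsilon$
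put $w_j=\epsilon_jy_j+ix_j$ and $w=w_1+w_2+w_3$. The values of $\re w$ for
$\epsilon=(+,+,-)$ and $\epsilon=(+,-,+)$ add up to $2y_1>0$. We choose one of
these two triples for which $w\ne0$. The Harish-Chandra module of
$\pi_{\epsilon_1}\otimes\pi_{\epsilon_2}\otimes\pi_{\epsilon_3}$ is
$$V=t_1t_2t_3\,e^{-\sum w_jt_j}\,\C[t_1,t_2,t_3].$$
The action of $\hf_\C$ is spanned by the multiplications with $t_1-t_2$ and
$t_2-t_3$, and by the Euler operator $\vartheta$. The quotient of $V$ by the
images of the first two is a copy of $\C[t]$, on which $\vartheta$ acts by
$$t^k\mapsto(k+3)t^k-wt^{k+1}.$$
Since $w\ne0$, the cokernel has dimension one.

A continuous $H$-invariant form $\eta$ defines a tempered distribution
$\psi\mapsto\eta(t_1t_2t_3\psi)$ on $\R^3$. It is supported in the octant
$\epsilon_jt_j\ge0$ and also in the line $t_1=t_2=t_3$, hence at the origin. It
annihilates the image of $\vartheta+3$. This operator is bijective on the jets
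of any finite order at the origin, and so $\eta=0$.
\end{proof}

\section{Higher homology}

In this section $G$ is linear. We write $K_H=K\cap H$. When $K_H$ is maximal
compact in $H$, the relative Lie algebra homology $H_p(\hf,K_H;V^\infty)$ is
the Schwartz homology of $H$ with values in $V^\infty$ (see \cite{CS}).

\begin{theorem}\label{higher}
Let $G$ be linear, $G/H$ real spherical and $V$ a Harish-Chandra module. Let
$p\ge0$.
\begin{enumerate}
\item The space $H_p(\hf,V^\infty)$ is finite dimensional and Hausdorff. So is
$H_p(\hf,K_H;V^\infty)$, if $K_H$ is maximal compact in $H$.
\item If {\rm(R)} holds, then the inclusion $V\subset V^\infty$ induces
isomorphisms
$$H_p(\hf,V)\simeq H_p(\hf,V^\infty),\qquad
H_p(\hf,K_H;V)\simeq H_p(\hf,K_H;V^\infty).$$
\end{enumerate}
\end{theorem}

For the proof we may assume that $G$ and $H$ are connected, since the
components of $H$ are accounted for by taking invariants of a finite group. In
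(1) we conjugate $H$ so that $K_H$ is maximal compact in it. In (2) this is
already the case.

We need some preparations. Let $\mathbb D(\X)$ be the commutative algebra of
invariant differential operators on $\X$, and let $r=\dim\af$. We consider
systems $D_1,\dots,D_r\in\mathbb D(\X)$ on the trivial module $\C$ whose
symbols are powers of the basic $K$-invariants on $\sf$. We call them {\it
scalar systems}. Let $\Sc$ be the Fr\'echet space of smooth functions on $\X$
all of whose derivatives decay faster than every exponential of the distance to
$o$, and let $\Sc'$ be its dual. For groups of rank one, results like the next
two lemmas are found in \cite{BO}, Sect.~2.

\begin{lemma}\label{exact}
For a scalar system the complex $\Kc(\Sc')$ is exact in positive degrees.
\end{lemma}

\begin{proof}
We recall two results of harmonic analysis on $\X$. Let $A(x,b)\in\af$ be
Helgason's composite distance, for $x\in\X$ and $b\in K/M$, and put
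\begin{align*}
\hat u(\lambda)(b)&=\int_\X u(x)e^{(\rho+\lambda)A(x,b)}\,dx,\\
\Pc_\lambda\psi(x)&=\int_{K/M}\psi(b)e^{(\rho-\lambda)A(x,b)}\,db.
\end{align*}
By a strip we mean a subset of $\af_\C^*$ on which $\re\lambda$ is bounded. Let
$\Zc_0$ be the space of entire functions on $\af_\C^*$ which decrease rapidly
on every strip, and let $\Zc=\Zc_0\hat\otimes C^\infty(K/M)$. The Paley--Wiener
theorem of \cite{Eg} and \cite{OSW} states that $u\mapsto\hat u$ is a
topological isomorphism of $\Sc$ onto the closed subspace $\Zc_W$ of those
$\psi\in\Zc$ for which $\Pc_\lambda\psi(\lambda)$ is $W$-invariant in
$\lambda$. (A Euclidean factor of $\X$ contributes a tensor factor for which
the statement is classical.)

Next, let $J_w(\lambda)$, $w\in W$, be the intertwining operators of the
spherical principal series, normalized to fix the constants. They satisfy
\begin{equation}\label{intert}
J_w(\lambda)\hat u(\lambda)=\hat u(w\lambda),\qquad
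\Pc_{w\lambda}J_w(\lambda)=\Pc_\lambda.
\end{equation}
The operator $J_w(\lambda)$ is a product of rank one operators, one for each
indivisible root $\alpha>0$ with $w\alpha<0$. The factor for $\alpha$ depends
only on $z=z_\alpha=\la\lambda,\alpha\ra/(2\la\alpha,\alpha\ra)$. It is
diagonal in a fixed orthonormal basis of each $K$-isotypic subspace, with
eigenvalues of the form
$$\frac{(c_1-z)_{k_1}(c_2-z)_{k_2}}{(c_1+z)_{k_1}(c_2+z)_{k_2}}.$$
Here $(x)_k=x(x+1)\cdots(x+k-1)$, the constants $c_i=c_{\alpha,i}$ are
positive, and the integers $k_i\ge0$ grow at most linearly with the $K$-type
(see \cite{JW} and \cite{He}, Ch.~III, \S11).

For $c>0$ and an integer $j\ge0$ we have
$$\frac{(c-z)_k}{(c+z)_k\,\Gamma(c+z)}
=\frac{(c-z)_k}{(c+z+2j)_k}\cdot\frac{(c+z+k)_{2j}}{\Gamma(c+z+2j)}.$$
For $|\re z|\le j$ the first factor on the right has modulus at most $1$, and
the second is $O((1+k)^{2j}e^{2|z|})$. Consequently, if $b$ is a polynomial and
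$$\beta(\lambda)=b(\lambda)\,e^{\sum\lambda_i^2}
\prod_\alpha\Gamma(c_{\alpha,1}+z_\alpha)^{-1}
\Gamma(c_{\alpha,2}+z_\alpha)^{-1},$$
with orthonormal coordinates $\lambda_i$ and the product over all indivisible
positive roots, then each $\beta J_w$ acts continuously on $\Zc$. Put
$$\Pi\psi(\lambda)=\sum_{w\in W}(\beta J_w\psi)(w^{-1}\lambda),\qquad
a(\lambda)=\sum_{w\in W}\beta(w^{-1}\lambda).$$
By (\ref{intert}), $\Pi$ maps $\Zc$ into $\Zc_W$, and on $\Zc_W$ it is
multiplication by $a$. It commutes with $W$-invariant polynomials.

The transposes of the $D_j$ act on $\Zc_W$ by $W$-invariant polynomials $d_j$.
These generate an ideal $\mathcal I\subset\C[\lambda]$ with a finite zero set.
Each $W$-orbit in this set contains a point with dominant real part, and there
the Gamma factors are finite and non-zero. We choose one such point in each
orbit, and let $b$ be $1$ at the chosen points and $0$ at all other zeros. Then
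$a$ and the $d_j$ have no common zero.

Let $\Oc$ be the algebra of entire functions of polynomial growth on every
strip. Division by one coordinate at a time gives $\Oc=\C+\mathfrak m\Oc$ for
every maximal ideal $\mathfrak m\subset\C[\lambda]$. Hence
$\Oc=\C[\lambda]+\mathcal I\Oc$, and by the Nullstellensatz
$$1=a_0a+a_1d_1+\dots+a_rd_r$$
with $a_j\in\Oc$. By averaging we make the $a_j$ invariant under $W$, so that
they act on $\Zc_W$. It follows that $a_0\Pi$ is a left homotopy inverse to the
inclusion of the Koszul chain complex of $\Zc_W$ into that of $\Zc$.

The $d_j$ are $r$ polynomials in $r$ variables with finitely many common zeros.
Hence the Koszul homology of $\Zc_0$ is
$\operatorname{Tor}_\bullet^{\C[\lambda]}(\C[\lambda]/\mathcal I,\Zc_0)$. For
any point $\lambda^0$ the functions $\lambda_i-\lambda_i^0$ form a regular
sequence on $\Zc_0$; the successive quotients are the analogous spaces on
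affine subspaces, the last one being $\C$. By induction on the length of a
$\C[\lambda]$-module, the Koszul homology of $\Zc_0$ is therefore finite
dimensional and concentrated in degree $0$. In particular the differentials
have closed range. Tensoring with the nuclear space $C^\infty(K/M)$, we find
that the Koszul homology of $\Zc$ is Hausdorff and concentrated in degree $0$.
That of $\Sc\simeq\Zc_W$ injects continuously into it, and so has the same
properties. The lemma follows by duality.
\end{proof}

\begin{lemma}\label{smooth}
For a scalar system there is $\varphi\in C_c^\infty(K\backslash G/K)$ such that
right convolution with $\varphi$ is homotopic to the identity on the Koszul
complexes of $\Ec(\C)$, $\Ac(\C)$ and $\Sc'$. The homotopy is given by right
convolution with compactly supported distributions. In particular the inclusion
$\Kc(\Ac(\C))\subset\Kc(\Sc')$ is a $G$-equivariant homotopy equivalence.
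\end{lemma}

\begin{proof}
The elliptic operator $\sum D_j^2$ has a compactly supported $K$-invariant
parametrix at $o$. Hence $1-\varphi=\sum D_jE_j$ in the commutative convolution
algebra of compactly supported $K$-biinvariant distributions, with $\varphi$
smooth. Contraction with $(E_1,\dots,E_r)$ is the required homotopy. The last
statement follows because convolution with $\varphi$ maps $\Sc'$ into
$\Ac(\C)$.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{higher}]
Write $C(\Mc)=\Hom_{K_H}(\bigwedge^\bullet(\hf/\kf_H),\Mc)$ for the relative
cochain complex, and $H^p(\Mc)$ for its cohomology. We shall prove:
\begin{enumerate}
\item[(i)] $H^p(V^{-\infty})$ is finite dimensional.
\item[(ii)] If (R) holds, then $H^p(V^{-\infty})\to H^p(V^*)$ is bijective.
\end{enumerate}

We first treat modules of the form
\begin{equation}\label{std}
V=Y\otimes F,\qquad Y=I(\C)\Big/\sum_jD_jI(\C),
\end{equation}
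where the $D_j$ form a scalar system and $F$ is a finite dimensional algebraic
representation of $\mathbf G$. By \cite{KR} the symbols of the $D_j$ form a
regular sequence in $S(\sf_\C)$, and $Y$ is a Harish-Chandra module. The
operators $D_j\otimes1$ on $I(\C)\otimes F\simeq I(F)$ form a system on $F$,
and $\Ac(F)\simeq\Ac(\C)\otimes F^*$. Consider the commutative diagram
$$\begin{CD}
C(V^{-\infty})@>>>C(\Kc(\Ac(F)))@<<<\Kc(\Ac(F)^\hf)\\
@VVV@VVV@VVV\\
C(V^*)@>>>C(\Kc(I(F)^*))@<<<\Kc((I(F)^*)^\hf)
\end{CD}$$
with total complexes in the middle and Taylor maps as vertical arrows.

All horizontal arrows are quasi-isomorphisms. For those on the left, note that
$\Kc(I(F)^*)$ resolves $V^*$ because the symbols form a regular sequence, and
that $\Kc(\Ac(F))$ resolves $V^{-\infty}$ by (\ref{cw}) and Lemmas \ref{exact}
and \ref{smooth}. For the lower right arrow, the Poincar\'e--Birkhoff--Witt
theorem shows that $I(F)$ is a projective $(\hf,K_H)$-module, so that
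$H^p(I(F)^*)=0$ for $p>0$. For the upper right arrow, Lemma \ref{smooth} allows
us to replace $\Ac(F)$ by $\Sc'\otimes F^*$. Now $\Sc\otimes F$ is a direct
summand of the space of $F$-valued Schwartz functions on $G$, and $G$ is a
principal $H$-bundle. By \cite{CS}, the $(\hf,K_H)$-homology of such a space
vanishes in positive degrees and is Hausdorff in degree $0$. Hence
$H^p(\Sc'\otimes F^*)=0$ for $p>0$, as required.

For the modules (\ref{std}), statement (ii) now follows from
Prop.~\ref{taylor}. For (i) we use the compactness argument of Cartan and
Serre. Let $f$ be as in Prop.~\ref{bar1}. For $c\ge0$ let $\Ec_c$ be the
quotient of the Fr\'echet space $\Ec(F)^\hf$ by the sections which are flat on
$\{f\le c\}$. Multiplication with cut-off functions of $f$ shows that
$\Ac(F)^\hf\to\Ec_c$ is surjective. By Prop.~\ref{vanish} this map induces a
quasi-isomorphism of Koszul complexes. Hence so does the restriction
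$\Ec_c\to\Ec_0$. For large $c$ the convolutions in Lemma \ref{smooth} define
maps $\Ec_c\to\Ec_0$. The restriction is then homotopic to convolution with
$\varphi$, which is a compact operator by Ascoli's theorem. Thus in every
degree the map $(u,u')\mapsto u*\varphi+du'$, where $u$ is a cocycle of
$\Kc(\Ec_c)$, is onto the cocycles of $\Kc(\Ec_0)$. By L.~Schwartz's theorem on
compact perturbations of surjections, the image of $d$ has finite codimension
in the cocycles. This proves (i) for the modules (\ref{std}).

Every Harish-Chandra module $V$ is a quotient of a module (\ref{std}). Indeed,
since $G$ is linear, every finite dimensional $K$-module is a quotient of an
algebraic representation $F$. So there is a surjection $I(\C)\otimes F\to V$.
It corresponds to an element of the finite dimensional $\mathbb D(\X)$-module
$(V\otimes F^*)^K$, and this module is annihilated by some scalar system.

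We now shift dimensions as in \cite{HT}. Let $0\to V_1\to V_2\to V\to0$ be
exact, with $V_2$ of the form (\ref{std}). There is an exact sequence
\begin{multline*}
H^{p-1}(V_2^{-\infty})\to H^{p-1}(V_1^{-\infty})\to H^p(V^{-\infty})\\
\to H^p(V_2^{-\infty})\to H^p(V_1^{-\infty}),
\end{multline*}
and a similar one for the algebraic duals. Statement (i) follows by induction
on $p$. Assume (ii) in degree $p-1$ for all modules. A diagram chase gives
injectivity in degree $p$ for all $V$. Injectivity for $V_1$ then gives
surjectivity for $V$. This proves (ii).

The chain complex for $H_\bullet(\hf,K_H;V^\infty)$ consists of nuclear
Fr\'echet spaces, and its strong dual is $C(V^{-\infty})$. By (i) and the open
mapping theorem for duals of such spaces, the differentials of the dual complex
have closed range. Hence so have those of the chain complex. Therefore
$H_p(\hf,K_H;V^\infty)$ is Hausdorff with dual $H^p(V^{-\infty})$. Since
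$H^p(V^*)$ is the algebraic dual of $H_p(\hf,K_H;V)$, the relative statements
of the theorem follow from (i) and (ii).

Finally let $\Mc$ be $V$ or $V^\infty$. The Casimir element of $\kf_H$ is
invertible on the complement of the $K_H$-invariants in
$\bigwedge^p(\hf/\kf_H)\otimes\Mc$. Hence the Hochschild--Serre spectral
sequence of the subalgebra $\kf_H$ takes the form
$$E^2_{p,q}=H_p(\hf,K_H;\Mc)\otimes H_q(\kf_H,\C)\ \Longrightarrow\
H_{p+q}(\hf,\Mc).$$
This gives the absolute statements, because finite dimensional homology of a
complex of Fr\'echet spaces is Hausdorff.
\end{proof}

\section{Weighted estimates}\label{est}

It remains to prove Prop.~\ref{vanish}. Here $G$ need not be linear, and $H$ is
connected. We fix a barrier $f$ and a system on $F$, and we use the notation
$\Cc$, $s$, $\delta$, $\ell$ of Section \ref{geo}. We may assume $\Cc\ne\X$.
Let $n=\dim\X$.

Fix a smooth non-decreasing function $\chi$ on $\R$ which is $0$ on
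$(-\infty,0]$ and $1$ on $[1,\infty)$. By a {\it weight of slope} $R\ge1$ we
mean a function $\phi=\Phi(s)$ on $\X\setminus\Cc$, where
$$\Phi(0)=0,\qquad\Phi'(t)=R+\sum_{k=1}^\infty\chi(t_k-t)$$
for some sequence with $t_1\le0$ and $t_{k+1}\le t_k-1$. Then $\Phi(t)=Rt$ for
$t\ge0$, and $R\le\Phi'(t)\le R+1+|t|$ for all $t$. Moreover
$\Phi'(t)\to\infty$ as $t\to-\infty$. The higher derivatives of $\Phi$ are
bounded independently of the weight.

The function $\e=|\nabla\phi|^{-1}$ will serve as the local unit of length. By
(B1),
\begin{equation}\label{scale}
\e\asymp\ell/\Phi'(s)\le\ell/R.
\end{equation}
On the ball of radius $\ell(x)/2$ about a point $x$ the oscillation of $s$ is
bounded. Hence $\ell$ and $\Phi'(s)$ are comparable there with their values at
$x$, and on this ball
\begin{equation}\label{symb}
\e(x)^j\,|\nabla^j\phi|\le C_jR^{1-j}\qquad(j\ge1).
\end{equation}
The constants are independent of $x$ and of the weight.

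On sections of $\bigwedge^b\C^r\otimes(G\times_KF^*)$ over $\X\setminus\Cc$ we
define
$$d_\phi=\e^{(b+1)m}e^{-\phi}\circ d\circ e^{\phi}\e^{-bm}.$$
Then $d_\phi^2=0$. Let $d_\phi^*$ be the formal adjoint with respect to a
$G$-invariant Hermitian metric and the measure $\e^{-n}dx$, and put
$$\Dc=d_\phi+d_\phi^*.$$
These operators commute with $H$.

We study $\Dc$ in the {\it rescaled charts} $y\mapsto g\exp(\e(go)y)$,
$y\in\sf$, which also trivialize the bundle. By (\ref{scale}) they are defined,
and (\ref{symb}) holds, on a ball $|y|\le cR$. We take $R$ so large that
$cR\ge2$. By (\ref{symb}) the coefficients of $\Dc$ and all their derivatives
are then uniformly bounded on the unit balls of these charts. Also $\Dc$ is
uniformly elliptic of order $m$ there, since the $p_j$ have no common zero in
$\sf\setminus\{0\}$. Thus the interior elliptic estimates hold with uniform
constants. As $m>n$, local $L^2$-bounds for $u$ and $\Dc u$ in these charts
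give local bounds for $u$ and for its modulus of continuity.

Let $\Bc$ be the Banach space of bounded continuous sections, of all degrees
$b$, over $\X\setminus\Cc$, with the supremum norm. We regard $\Dc$ as a closed
operator with domain $\{u\in\Bc\mid\Dc u\in\Bc\}$, where $\Dc u$ is taken in
the sense of distributions.

\begin{lemma}\label{apriori}
There are constants $R_0$ and $C$ such that for every weight of slope
$R\ge R_0$ and every $u$ in the domain of $\Dc$,
$$\|u\|\le C\|(\Dc+i\tau)u\|,$$
provided that either $\tau=1$, or $0\le\tau\le1$ and $u$ is $H$-invariant.
\end{lemma}

\begin{proof}
Suppose not. Then there are weights $\phi_\nu$ with slopes $R_\nu\to\infty$,
numbers $\tau_\nu\to\tau$ and sections $u_\nu$ such that
$$\|u_\nu\|=1,\qquad\|(\Dc_\nu+i\tau_\nu)u_\nu\|\to0.$$
We may assume that all $\tau_\nu$ equal $1$ or that all $u_\nu$ are invariant.
Choose $g_\nu$ with $|u_\nu(g_\nu o)|\ge\frac12$, and pass to a subsequence as
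in (B2). Put $\e_\nu=|\nabla\phi_\nu(g_\nu)|^{-1}$.

We work in the rescaled chart at $g_\nu$. These charts exhaust $\sf$. Since
$\e_\nu\to0$, the operator $\e_\nu^mD_j$ converges to $p_j(\partial_y)$. By
(\ref{symb}) the function $\phi_\nu-\phi_\nu(g_\nu o)$ converges to
$\la X,y\ra$, and hence $\e_\nu|\nabla\phi_\nu|$ converges to $1$. All these
limits are locally uniform with all derivatives. Therefore the coefficients of
$\Dc_\nu$ converge in the same sense to those of an operator $\Dc_\infty$ with
constant coefficients. Its full symbol $\sigma(\xi)$ is the sum of
$\sum_jp_j(X+i\xi)\,\mathbf e_j\wedge$ and its adjoint, so that
$$\sigma(\xi)^2=\sum_j|p_j(X+i\xi)|^2.$$

By the interior estimates a subsequence of the $u_\nu$ converges locally
uniformly to a bounded function $u$ on $\sf$, with $u(0)\ne0$ and
$(\Dc_\infty+i\tau)u=0$. Its Fourier transform satisfies
\begin{equation}\label{fourier}
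\Big(\tau^2+\sum_j|p_j(X+i\xi)|^2\Big)\hat u=0.
\end{equation}
For $\tau=1$ this is already a contradiction.

Suppose the $u_\nu$ are invariant. Let $T\in\tf$, and let
$T_\nu\in\hf^{g_\nu}$ be a corresponding sequence in (B2). The section
$g\mapsto u_\nu(g_\nu g)$ is annihilated by the left derivative along
$\e_\nu T_\nu$. In the chart, this operator is the derivative in $y$ along the
$\sf$-component of $T_\nu$, plus a first order operator whose coefficients are
$O(\e_\nu|T_\nu|)$, locally uniformly with all derivatives. By (\ref{scale}) we
have $\e_\nu|T_\nu|=O(R_\nu^{-1})$. Hence $\partial_Tu=0$. Thus $\hat u$ is
supported in the orthogonal complement of $\tf$. By (B2) the factor in
(\ref{fourier}) has no zero there. So $u=0$, which is again a contradiction.
\end{proof}

Let $\Bc^\infty$ be the space of smooth $H$-invariant sections $u$ over
$\X\setminus\Cc$ for which $\e^j\nabla^ju$ is bounded for every $j\ge0$. It is
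preserved by $d_\phi$ and $d_\phi^*$.

\begin{lemma}\label{solve}
For every weight of slope $R\ge R_0$ the complex $(\Bc^\infty,d_\phi)$ is
exact.
\end{lemma}

\begin{proof}
We first show that $\Dc+i$ maps its domain onto $\Bc$. Let $v\in\Bc$ have
compact support. Since $\Dc$ is formally self-adjoint in $L^2(\e^{-n}dx)$, we
have $\|(\Dc-i)\psi\|_2\ge\|\psi\|_2$ for all test sections $\psi$. The
Hahn--Banach theorem gives $u\in L^2(\e^{-n}dx)$ with $(\Dc+i)u=v$. On the unit
balls of the rescaled charts $\e^{-n}dx$ is uniformly comparable with Lebesgue
measure. Hence $u\in\Bc$ by the interior estimates, and $\|u\|\le C\|v\|$ by
Lemma \ref{apriori}. For general $v\in\Bc$ we apply this to a sequence of
cut-offs of $v$, and pass to a locally uniformly convergent subsequence of the
solutions.

By Lemma \ref{apriori} the solution is unique, so it is $H$-invariant if $v$
is. Thus $\Dc+i$ is invertible on $\Bc^H$. On this space the estimate in Lemma
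\ref{apriori} is uniform for $0\le\tau\le1$. By the Neumann series we can
therefore decrease $\tau$ from $1$ to $0$ in steps of length at most $1/(2C)$,
and conclude that $\Dc$ is invertible on $\Bc^H$. The higher interior estimates
show that $\Dc$ is bijective on $\Bc^\infty$.

Let now $v\in\Bc^\infty$ with $d_\phi v=0$, and write $v=\Dc u$. Then
$$\Dc d_\phi^*u=d_\phi d_\phi^*u=d_\phi v=0.$$
Hence $d_\phi^*u=0$ and $v=d_\phi u$.
\end{proof}

We can now prove Prop.~\ref{vanish}. Let $v$ be a cocycle of degree $b$ in
$\Kc(\Ac(F)^\hf_\Cc)$. We adapt the weight to $v$. By $H$-invariance all
derivatives of $v$ are $O(e^{k\delta})$ for one fixed $k$. By (B1) we can
choose $R\ge R_0$ such that they are $O(e^{Rs})$ on $\{s\ge0\}$. Since $v$ is
flat on $\Cc$, which is compact modulo $H$, condition (B1) also shows that on
$\{s\le0\}$ all derivatives are $O(e^{ks})$ for every $k$. We can therefore
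choose the numbers $t_k$ such that
$$|\nabla^jv|\le e^{(R+k)s}\qquad(s\le t_k,\ j\le k).$$
For $t_{k+1}\le s\le0$ we have $e^{-\phi}\le e^{-(R+k)s}$. Hence each
$e^{-\phi}\nabla^jv$ is bounded, and (\ref{symb}) gives
$\e^{bm}e^{-\phi}v\in\Bc^\infty$.

This section is closed for $d_\phi$. If $b=0$, Lemma \ref{solve} gives $v=0$.
If $b>0$, it gives $u_1\in\Bc^\infty$ of degree $b-1$ such that
$$v=du\quad\text{on }\X\setminus\Cc,\qquad u=e^\phi\e^{-(b-1)m}u_1.$$
The section $u$ is $H$-invariant and satisfies
$$|\nabla^ju|\le C_j\,e^\phi\,\e^{-j-(b-1)m}.$$
On $\{s\ge0\}$ the function $\e$ is bounded below and
$e^\phi=e^{Rs}=O(e^{CR\delta})$. So all derivatives of $u$ have a common
exponential bound there. On $\{s\le0\}$ we have $\e^{-1}=O(\ell^{-2})$ by
(\ref{scale}) and (B1), whereas $e^\phi=O(\ell^k)$ for every $k$, because
$\Phi'(t)\to\infty$ as $t\to-\infty$. Hence the extension of $u$ by zero is
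smooth on $\X$ and flat on $\Cc$. It belongs to $\Kc(\Ac(F)^\hf_\Cc)$, and
$du=v$ on all of $\X$. This proves Prop.~\ref{vanish}, and with it
Thms.~\ref{main} and \ref{higher}.

\end{document}
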